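# Minimal vertex covers of random graphs just above mean degree *e*: The exact cubic law and infinite-step replica symmetry breaking

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimal vertex cover density $x_0(c)$ of a random graph equals the replica-symmetric value $x_{\rm RS}(c)$ up to mean degree $c=e$. Beyond this point it is usually estimated by survey propagation. We prove two results for $c$ just above $e$. First, $x_0(c)=x_{\rm RS}(c)+(\kappa+o(1))(c-e)^3/e^4$, where the finite positive constant $\kappa$ is given by an explicit variational formula. Second, on a whole interval above $e$, every additional step of replica symmetry breaking strictly improves the mean field bound. Therefore neither survey propagation nor any other finite-step scheme gives the true minimum there. Both proofs treat cavity messages as commuting operators on a random energy landscape.

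**Keywords:** vertex cover, spin glass, replica symmetry breaking, survey propagation, long range frustration

## 1. Introduction

Vertex cover on random graphs is a standard testing ground for the statistical physics of optimization, reviewed by Zhao and Zhou [1]. For mean degree $c\le e$, leaf removal solves the problem and the replica-symmetric (RS) formula is exact [2–4]. For $c>e$, Ref. [1] presents two estimates of the minimum. One comes from survey propagation, the one-step replica-symmetry-breaking (1RSB) theory [5]. The other comes from the long range frustration theory [6]. Both agree closely with algorithmic results, but neither is proved to be exact.

Hartmann and Weigt [7] expected full replica symmetry breaking to set in at $c=e$, and the stability of 1RSB solutions was examined by non-rigorous methods in Refs. [8–10]. On random $d$-regular graphs the 1RSB formula is now known to be exact if and only if $d\ge20$ [11–13]. For Poisson degrees, the mean field hierarchy gives rigorous bounds [14], and the recently proved Mézard–Parisi formula [15–17] shows that these bounds converge to the true value. That formula is an infimum over all depths. It does not say how $x_0(c)$ behaves at the transition, or whether a finite depth suffices.

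In this paper we answer both questions near $c=e$. We determine $x_0(c)$ up to $o((c-e)^3)$, and we prove that no finite depth suffices. Fractional cavity fields, which we use, go back to Refs. [3, 18]. A cubic law of a similar kind was studied for random MAX 2-SAT in Ref. [19]. Infinite-step symmetry breaking is known for the Sherrington–Kirkpatrick model [20, 21], and the strategy of refuting a finite-step optimum by inserting one more level is that of Ref. [20].

Section 2 defines the problem and the mean field hierarchy, and Sec. 3 states the results. Section 4 represents messages by operators. Section 5 derives two inequalities on long range frustration. The two theorems are proved in Secs. 6 and 7, and Sec. 8 lists what remains open.

## 2. The vertex cover problem

### 2.1 Energy density

A vertex cover contains at least one end of every edge, so its complement is an independent set. In the random graph $G(N,c/N)$, the relative size of a minimum cover converges in probability to a constant $x_0(c)$ [22]. We work with $\alpha(c)=1-x_0(c)$. The RS value is

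$$\alpha_{\rm RS}=1-x_{\rm RS}=\frac{2W+W^2}{2c},\qquad We^W=c. \tag{1}$$

Throughout, $\varepsilon=\ln c-1$ is small and positive, so that $W=1+\varepsilon/2+O(\varepsilon^2)$.

### 2.2 Spin glass model

Let $\mathcal M_0=[0,1]$, and let $\mathcal M_k$ be the compact space of probability measures on $\mathcal M_{k-1}$. A *message* of depth $r$ is an element $a\in\mathcal M_r$. It generates a chain $a^0=a,a^1,\dots,a^r$, in which each term is sampled from the previous one. The last term $h=a^r\in[0,1]$ is the cavity field. Intuitively, $h$ is the cost of forcing a vertex into the cover, and step $k$ describes how this cost varies among clusters of level $k$.

Fix reweighting parameters $0<y_1<\dots<y_r$. For a bounded function $X$ of the fields of several messages with independent chains, put

$$X_r=X,\qquad X_{k-1}=\frac1{y_k}\ln \mathbb E_k\,e^{y_kX_k},\qquad [\![X]\!]=X_0, \tag{2}$$

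where $\mathbb E_k$ averages over step $k$ of the chains. A *trial* consists of these parameters and a probability measure $\mu$ on $\mathcal M_r$. Its value is

$$P=\mathbb E\,[\![(1-h_1-\dots-h_d)_+]\!]-\frac c2\,\mathbb E\,[\![-\min(h_1,h_2)]\!], \tag{3}$$

where $d$ is Poisson with mean $c$ and the messages are drawn independently from $\mu$. The two terms describe adding a vertex and adding an edge. For $r=1$ and $h\in\{0,1\}$, Eq. (3) is the functional behind the survey propagation equation of Ref. [1].

Let $\alpha_r(c)$ be the infimum of $P$ over trials of depth $r$. Adding a deterministic step shows that $\alpha_{r+1}\le\alpha_r$. Put $\alpha_\infty=\inf_r\alpha_r$.

We use the Mézard–Parisi formula in the following form. Give $s\in\{0,1\}^N$ the weight $\exp(\beta\sum_i s_i-\beta\sum_{(i,j)}s_is_j)$, with a Poisson$(cN/2)$ number of uniform edges, and let $t=1-e^{-\beta}$. Then the limit of $N^{-1}\mathbb E\ln Z$ is the infimum of

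$$\mathbb E\,\Big[\!\!\Big[\ln\Big(1+e^\beta\prod_{j\le d}(1-t\theta_j)\Big)\Big]\!\!\Big]-\frac c2\,\mathbb E\,[\![\ln(1-t\theta_1\theta_2)]\!]. \tag{4}$$

The infimum is over all depths, all laws of messages with final values $\theta\in[0,1]$, and all parameters $0<m_1<\dots<m_r<1$ in place of the $y_k$. The upper bound is from Ref. [14], and the lower bound is from Refs. [15–17]. (Reference [17] has no one-body term but allows several clause types. The field is recovered from clauses $\beta(s_i+s_j)/2n$ of intensity $n\to\infty$, whose other contributions cancel between the vertex and edge terms.)

Set $e^{-\beta h}=1-t\theta$ and $y_k=\beta m_k$. The two logarithms in Eq. (4) are then within $\ln2$ of $\beta(1-\sum h_j)_+$ and $-\beta\min(h_1,h_2)$, respectively. The limit of $N^{-1}\mathbb E\ln Z$ is within $\ln 2$ of $\beta\alpha$. Letting $\beta\to\infty$ gives

$$\alpha(c)=\alpha_\infty(c). \tag{5}$$

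## 3. Asymptotics near $c=e$

Every message $a$ has a *dual* $a^*$. To define it, take $X=-h$ in Eq. (2), reweight step $k$ of the chain by $e^{y_k(X_k-X_{k-1})}$, and replace the final field $h$ by $1-h$. This is the output of a vertex whose only input is $a$. A second application cancels the reweighting, so $a^{**}=a$.

A trial is *self-dual* if $\mu$ is invariant under $a\mapsto a^*$. For such a trial, put

$$f_k=\mathbb E\,[\![(1-h_1-\dots-h_k)_+]\!],\qquad V=\tfrac14-f_2,\qquad C=\tfrac14-\tfrac32f_2+f_3 . \tag{6}$$

We shall see that $V>0$ implies $C>0$. Define

$$\kappa_r=\sup\frac{V^3}{12\,C^2},\qquad \kappa=\kappa_\infty=\sup_r\kappa_r, \tag{7}$$

where the first supremum is over self-dual trials of depth $r$ with $V>0$. These constants do not involve $c$.

**Theorem 1.** *For every $r\in\{0,1,\dots,\infty\}$, as $c\downarrow e$,*

$$\alpha_r(c)=\alpha_{\rm RS}(c)-(\kappa_r+o(1))\,\varepsilon^3/c .$$

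*In particular,*

$$x_0(c)=x_{\rm RS}(c)+(\kappa+o(1))\,\frac{(c-e)^3}{e^4}. \tag{8}$$

*The constants satisfy*

$$\kappa_0=\frac1{36}<\frac{\ln^3(4/3)}{24\,\ln 9\,\ln^2(9/8)}\le\kappa_1\le\kappa_2\le\dots\le\kappa\le\frac{125}{36}. \tag{9}$$

The logarithmic expression in Eq. (9) is approximately $0.0325$.

**Theorem 2.** *There is $c_1>e$ such that, for every $c\in(e,c_1)$,*

$$\alpha_0(c)>\alpha_1(c)>\alpha_2(c)>\cdots>\alpha(c).$$

Thus on this interval survey propagation strictly underestimates $x_0(c)$, even if it is optimized over $y$ and extended to real fields. So does every other finite-step scheme.

## 4. Messages acting on an energy landscape

### 4.1 The cascade

We use Ruelle's cascade [23] at zero temperature. In a tree of depth $r$, each node at depth $k-1$ gives its children the increments $\xi/y_k$, where the $\xi$ form a Poisson process of intensity $e^{-\xi}d\xi$. The score $\omega_\gamma$ of a leaf $\gamma$ is the sum of the increments along its path. Its *gap* is $g_\gamma=\max\omega-\omega_\gamma$. The gap of a node is the smallest gap of a leaf below it. Trees are identified up to relabelling.

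A message *decorates* the tree by running its chain along the branches, independently for different children. This gives a field $h_\gamma$ at each leaf. We need two standard properties [24, 25].

**Invariance.** *Decorate the tree with independent messages, and add $X_\gamma$ to each score. The result has the law of the original scores shifted by $[\![X]\!]$, decorated independently by the chain with reweighting factors $e^{y_k(X_k-X_{k-1})}$.*

Indeed, $X-[\![X]\!]=\sum_k(X_k-X_{k-1})$, and each reweighting factor has conditional mean one. The Poisson marking theorem therefore applies level by level. In particular,

$$[\![X]\!]=\mathbb E\,\big(\max(\omega+X)-\max\omega\big). \tag{10}$$

**Growth.** *Measure the gaps of the children of a node relative to the gap of that node. At depth $k-1$ they are $0$ and the jump times of a birth process with rate $ny_k-y_{k-1}$ when $n$ children are present, where $y_0=0$. These processes are independent.*

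To see this, note that the best scores of the children form a Poisson process of intensity proportional to $e^{-y_k\omega}d\omega$. Their subtrees, measured from those scores, are independent marks, with law reweighted by $e^{y_k\cdot\text{best score}}$. Hence the nonzero relative gaps at a node of depth $k-1$ are Poisson with intensity $\zeta y_ke^{y_kt}dt$, where $\zeta$ is a Gamma variable of shape $1-y_{k-1}/y_k$. This mixture is the stated birth process.

Summing the rates shows that the number of depth-$k$ nodes with gap at most $t$ is a Yule process of rate $y_k$.

### 4.2 Operators

A *state* is a pair $z=(g,\tau)$, where $g$ is the tree of gaps and $\tau$ is independent and uniform on $[0,1)$. A message $a$ moves $z$ to $z'=(g',\tau')$ by

$$\Delta=\min_\gamma(g_\gamma+h_\gamma)\in[0,1],\quad g'_\gamma=g_\gamma+h_\gamma-\Delta,\quad \chi=\mathbb 1\{\Delta>\tau\},\quad \tau'=\tau-\Delta+\chi .$$

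One may picture the scores as rounded to integers with a random offset. The leaves with gap at most $\tau$ are then the optimal clusters, and $\chi=1$ means that the optimum has worsened by one.

By invariance, $g'$ has the law of $g$, and the fields $1-h_\gamma$ decorate $g'$ as $a^*$ would. Applying these fields returns $g$, with $\Delta$ replaced by $1-\Delta$. Therefore

$$(z,\chi,z')\text{ under }a\ \text{ has the law of }\ (z',1-\chi,z)\text{ under }a^*. \tag{11}$$

On the real $L^2$ space of states, define

$$U_a\psi=\mathbb E[\psi(z')\mid z],\quad M_a\psi=\mathbb E[(1-\chi)\psi(z')\mid z],\quad S_a=M_a1,\quad R_a=1-S_a .$$

Both operators are contractions, and $U_a^\dagger=U_{a^*}$. Since $R_a=\mathbb P(\Delta>\tau\mid z)$, Eq. (10) gives

$$\langle1,S_a\rangle=[\![1-h_a]\!],\qquad \langle R_a,R_b\rangle=\mathbb E\min(\Delta_a,\Delta_b)=-[\![-\min(h_a,h_b)]\!]. \tag{12}$$

Let $a\oplus b$ be the message with field $\min(1,h_a+h_b)$, formed from independent chains. Let $\mathbf 0$ and $\mathbf 1$ be the constant messages, so that $M_{\mathbf 0}=I$ and $M_{\mathbf 1}=0$. Applying two messages in succession gives $M_aS_b=S_{a\oplus b}$. The $M_a$ therefore commute on the closed span $\mathcal H$ of the vectors $S_b$.

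Define $JS_a=R_{a^*}$. By Eq. (11), $\langle R_{a^*},\psi\rangle=\langle1,M_a\psi\rangle$, so

$$\langle JS_a,M_bS_{a'}\rangle=\langle1,S_{a\oplus b\oplus a'}\rangle .$$

The right side is symmetric in the three messages. Taking $b=\mathbf 0$ shows that $J$ is well defined and symmetric. Also $J1=1$ and $J^2=I$. Hence $J$ extends to a self-adjoint isometry of $\mathcal H$, and each $JM_b$ is self-adjoint.

For a finite signed measure $\sigma$ on messages, put

$$G_\sigma=\int(I-M_a)\,\sigma(da),\qquad R_\sigma=G_\sigma1,\qquad u_\sigma=R_\sigma-\langle1,R_\sigma\rangle .$$

The preceding relations give

$$\langle J\psi,G_\sigma\psi'\rangle=\langle JG_\sigma\psi,\psi'\rangle,\qquad \langle 1,R_a+R_{a^*}\rangle=1,\qquad Ju_\sigma=-u_{\sigma^*}. \tag{13}$$

We now describe a trial by the measure $\rho=c\mu$. Averaging over the Poisson degree in Eq. (3) gives

$$\Psi(\rho):=cP=\langle1,Q_\rho1\rangle+\tfrac12\|R_\rho\|^2,\qquad Q_\rho=c\,e^{-G_\rho},\qquad\|Q_\rho\|\le c. \tag{14}$$

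### 4.3 Survey propagation

One step of survey propagation replaces $\rho$ by $\Phi\rho$, which is $c$ times the law of $(a_1\oplus\dots\oplus a_d)^*$. Its displacement is

$$D(\rho)=R_{\Phi\rho}-R_\rho=JQ_\rho1-R_\rho .$$

Along a line $\rho+s\sigma$, Eqs. (13) and (14) give

$$\Psi'=-\langle D,R_\sigma\rangle,\qquad \Psi''=\|R_\sigma\|^2+\langle JR_\sigma,QR_\sigma\rangle, \tag{15}$$

with $D$ and $Q$ evaluated at the current point.

Take $\sigma=\Phi\rho-\rho$. Then $\Psi'=-\|D(\rho)\|^2$ at $s=0$, and $\Psi''\le(1+c)\|D(\rho)\|^2$ on $[0,1]$. For a trial of depth $r$, the choices $s=1/(1+c)$ and $s=1$ yield

$$\|D(\rho)\|^2\le2(1+c)\,(\Psi(\rho)-c\alpha_r),\qquad \Psi(\Phi\rho)-c\alpha_r\le c^2\,(\Psi(\rho)-c\alpha_r). \tag{16}$$

Next let $p=\rho(\{\mathbf 1\})$ and $q=c-\rho(\{\mathbf 0\})$. The output of a vertex is $\mathbf 1$ if all its inputs are $\mathbf 0$, and it is $\mathbf 0$ if some input is $\mathbf 1$. Thus one step produces $p'\ge ce^{-q}$ and $q'\le ce^{-p}$.

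This is the leaf-removal recursion [2, 4]. Started from $(0,c)$, it converges monotonically to a pair $A\le B$ with $A=ce^{-B}$ and $B=ce^{-A}$. Either $A=B=W$, or, writing $B-A=2\lambda$,

$$A,B=\lambda\coth\lambda\mp\lambda,\qquad \varepsilon=\lambda\coth\lambda-1-\ln\frac{\sinh\lambda}{\lambda}.$$

The last function is increasing and behaves as $\lambda^2/6$ near zero. For small $\varepsilon$, a fixed number of steps, depending only on $c$, therefore makes any trial *reduced*, meaning that

$$1-3\sqrt\varepsilon\le p\le q\le1+3\sqrt\varepsilon .$$

By Eq. (16), $c\alpha_r$ is the infimum of $\Psi$ over reduced trials, and these steps map minimizers to minimizers.

Let $\nu$ be the restriction of $\rho$ to messages other than $\mathbf 0$ and $\mathbf 1$. Its mass is $q-p$, and $Q_\rho=ce^{-p}e^{-G_\nu}$. Hence

$$Q_\rho=I+O(\sqrt\varepsilon)\quad\text{in operator norm} \tag{17}$$

for reduced trials, for their images under $\Phi$, and for mixtures of these. The constant is absolute, and in particular does not depend on the depth.

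## 5. Long range frustrations

Let $\nu$ be a self-dual measure of mass $\ell$. By Eq. (13), $\langle1,R_\nu\rangle=\ell/2$. Put

$$\Gamma=G_\nu-\ell/2,\qquad u=\Gamma1,\qquad V=\|u\|^2,\qquad C=\langle u,\Gamma u\rangle .$$

Since $Ju=-u$, we have

$$\langle1,\Gamma1\rangle=0,\qquad\langle1,\Gamma^21\rangle=-V,\qquad\langle1,\Gamma^31\rangle=-C. \tag{18}$$

For $\ell=1$ we have $\Gamma=\frac12-\int M_a\,d\nu$ and $f_1=\frac12$, and Eq. (18) reproduces Eq. (6). In general $V$ and $C$ scale as $\ell^2$ and $\ell^3$.

Intuitively, $R_\nu(z)$ counts the vertices that are uncovered in every optimal cluster. Its variance $V$ measures how strongly distant vertices freeze together.

Let $\Pi$ be the measure of $(z,\chi,z')$ when $a$ is drawn from $\nu$. It has mass $\ell$, and by Eq. (11) it is invariant under $(z,\chi,z')\mapsto(z',1-\chi,z)$. Write $u'=u(z')$. Then

$$C=\frac\ell2V-\int(1-\chi)uu'\,d\Pi=\frac14\int(u-u')^2d\Pi=\frac12\int(1-\chi)(u-u')^2d\Pi. \tag{19}$$

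So $C$ is a Dirichlet form. We show that it controls both the higher-order terms and $V$ itself.

### 5.1 Higher-order terms

We claim that

$$V^2\le\|\Gamma u\|^2\le9\,\ell\,C. \tag{20}$$

The first inequality follows from $\langle1,\Gamma u\rangle=-V$.

For the second, use $\int M_a1\,d\nu=\ell/2-u$ to write

$$\Gamma u=u^2-\int\mathbb E[(1-\chi)(u'-u)\mid z]\,\nu(da).$$

By the Cauchy–Schwarz inequality and Eq. (19), the integral has norm at most $\sqrt{2\ell C}$.

To bound $u^2$, note that $u=\int\mathbb E[\chi-\frac12\mid z]\,d\nu$. Reversal gives

$$\mathbb Eu^4=\frac12\int(\chi-\tfrac12)(u^3-u'^3)\,d\Pi\le\frac34\int|u-u'|\,u^2\,d\Pi\le\frac32\sqrt{\ell C\,\mathbb Eu^4}.$$

Here we used $|u^3-u'^3|\le\frac32|u-u'|(u^2+u'^2)$. Thus $\|u^2\|\le\frac32\sqrt{\ell C}$. Since $\frac32+\sqrt2<3$, Eq. (20) follows.

### 5.2 The variance

Split $u=\bar u+u_1$, where $\bar u(g)=\int_0^1u(g,\tau)\,d\tau$. Then $V=\mathbb E\bar u^2+V_1$, with $V_1=\|u_1\|^2$. We bound the two parts in turn.

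The operator $L=\int(I-U_a)\,d\nu$ is self-adjoint and nonnegative, and $\langle u,Lu\rangle=2C$ by Eq. (19). It commutes with averaging over $\tau$, because a move only rotates $\tau$ modulo one. Hence $\langle u_1,Lu_1\rangle\le2C$. Moreover $\tau'-\tau=\chi-\Delta$, which gives

$$L(\tfrac12-\tau)=u_1 .$$

The spectral measure of the vector $\frac12-\tau$ for $L$ therefore has mass $1/12$, second moment $V_1$, and third moment at most $2C$. Hölder's inequality yields

$$V_1^3\le C^2/3. \tag{21}$$

It remains to bound $\bar u$. The idea is that the landscape just beyond any gap contains a fresh copy of its own top.

Fix $\tau,\sigma\ge0$ with $\tau+\sigma<1$, and condition on the part of the tree with gaps at most $\tau$. Consider the ancestors of the best leaf. Their birth rates increase with the number of children already present. By thinning, their births after time $\tau$ therefore contain fresh birth processes started from one child, independent of the conditioning.

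Keep the best leaf, its ancestors, and the children selected by this thinning together with their subtrees. Subtract $\tau$ from the gaps in those subtrees. The result is a copy $g^\circ$ of $g$, independent of the conditioning.

For a common decoration we have $\Delta\le\tau+\Delta^\circ$, and so $u(g,\tau+\sigma)\le u(g^\circ,\sigma)$. Also $u(g,\cdot)$ is nonincreasing, and $u(g,\tau)$ is determined by the conditioning. Consequently

$$\begin{aligned}
V_1&=\iint_{\tau+\sigma<1}\mathbb E\,\big(u(g,\tau)-u(g,\tau+\sigma)\big)^2\,d\tau\,d\sigma\\
&\ge\iint_{\tau+\sigma<1}\mathbb E\,\big(u(g,\tau)-u(g^\circ,\sigma)\big)_+^2\,d\tau\,d\sigma\\
&=\frac12\iint_{\tau+\sigma<1}\mathbb E\,\big(u(g,\tau)-u(g^\circ,\sigma)\big)^2\,d\tau\,d\sigma\ \ge\ \int_0^1(1-\tau)\operatorname{Var}u(g,\tau)\,d\tau .
\end{aligned}$$

The equality in the last line uses independence and the symmetry between $\tau$ and $\sigma$.

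Now write

$$\bar u=\int_0^12(1-\tau)\,u\,d\tau+\int_0^1(2\tau-1)\,u_1\,d\tau .$$

The first term has variance at most $2V_1$, by Jensen's inequality and the preceding bound. The second has variance at most $V_1/3$, by Cauchy–Schwarz. Since $\mathbb E\bar u=0$ and $\sqrt2+1/\sqrt3<2$, we obtain $\mathbb E\bar u^2\le4V_1$. Thus $V\le5V_1$, and Eq. (21) gives, at every depth,

$$\frac{V^3}{12\,C^2}\le\frac{125}{36}. \tag{22}$$

## 6. The cubic law

We now prove Theorem 1. Write $\Psi_{\rm RS}=c\alpha_{\rm RS}=W+W^2/2$.

### 6.1 The constants

At depth zero $\bar u=0$, so Eq. (21) gives $\kappa_0\le1/36$. A uniform field on $[0,1]$ is self-dual and has $f_2=1/6$ and $f_3=1/24$. It attains this bound.

At depth one, take $y_1=\ln9$ and the single message that gives $h=1$ with probability $3/4$ and $h=0$ otherwise. This message is self-dual, and $f_k=\ln(1+8\cdot4^{-k})/\ln9$. Hence

$$V=\frac{\ln(4/3)}{2\ln9},\qquad C=\frac{\ln(9/8)}{2\ln 9}.$$

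Adding a deterministic step shows that $\kappa_r\le\kappa_{r+1}$. Together with Eq. (22), this proves Eq. (9).

### 6.2 Upper bound on $\alpha_r$

Fix a self-dual trial $\mu$ with $V>0$. For small $s>0$, let $\rho$ consist of $s\mu$, a mass $W-s/2$ at $\mathbf 1$, and the remaining mass at $\mathbf 0$. Then $G_\rho=W+s\Gamma$. Equations (14) and (18) give

$$\Psi(\rho)=\Psi_{\rm RS}-\frac{W-1}2\,s^2V+\frac W6\,s^3C+O(s^4).$$

The choice $s=\varepsilon V/C$ gives $\Psi=\Psi_{\rm RS}-\varepsilon^3V^3/(12C^2)+O(\varepsilon^4)$. Taking the supremum over $\mu$ after $\varepsilon\to0$, we obtain

$$c\alpha_r\le\Psi_{\rm RS}-(\kappa_r-o(1))\,\varepsilon^3 .$$

### 6.3 Lower bound on $\alpha_r$

Let $\rho$ be any reduced trial. Its nonconstant part $\nu$ has mass $\ell\le6\sqrt\varepsilon$. Split it into $\nu_\pm=(\nu\pm\nu^*)/2$, and let $\Gamma,u,V,C$ refer to the self-dual measure $\nu_+$. Put

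$$\tilde\Gamma=G_{\nu_-}-\langle1,R_{\nu_-}\rangle,\qquad\tilde u=\tilde\Gamma1,\qquad b=\langle1,R_\rho\rangle .$$

Then $G_\rho=b+\Gamma+\tilde\Gamma$, and both $\Gamma$ and $\tilde\Gamma$ have norm at most $2\ell$. By Eq. (13), $J\tilde u=\tilde u$, so the vectors $1,u,\tilde u$ are mutually orthogonal. With $Z=\langle1,e^{-\Gamma-\tilde\Gamma}1\rangle$, Eq. (14) becomes

$$\Psi=cZe^{-b}+\tfrac12b^2+\tfrac12V+\tfrac12\|\tilde u\|^2 .$$

Use $b^2/2\ge Wb-W^2/2$ and $cZe^{-b}=We^{W-b+\ln Z}\ge W(1+W-b+\ln Z)$. This gives

$$\Psi\ge\Psi_{\rm RS}+W\ln Z+\tfrac12V. \tag{23}$$

To expand $Z$, write $e^{-\tilde\Gamma}=I-\tilde\Gamma+\tilde\Gamma^2E$, where $E=\frac12I+O(\ell)$ is a power series in $\tilde\Gamma$. All the operators commute, and Eq. (13) lets us move factors across the inner product. The three resulting terms are

$$\begin{aligned}
\langle1,e^{-\Gamma}1\rangle&=1-V/2+C/6+O(\|\Gamma u\|^2),\\
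\langle1,\tilde\Gamma e^{-\Gamma}1\rangle&=\langle\tilde u,\,e^{-\Gamma}1-1+u\rangle=O(\|\tilde u\|\,\|\Gamma u\|),\\
\langle1,\tilde\Gamma^2Ee^{-\Gamma}1\rangle&=\langle\tilde u,Ee^{-\Gamma}\tilde u\rangle=(\tfrac12+O(\ell))\|\tilde u\|^2 .
\end{aligned}$$

The third term absorbs the second, at a cost $O(\|\Gamma u\|^2)$. By Eq. (20),

$$Z\ge1-V/2+(1-O(\ell))\,C/6 .$$

Equation (20) also gives $V^2=O(\ell C)$, while $C\le2\ell^3$ gives $C^2=O(\ell C)$. The same lower bound, without the leading $1$, therefore holds for $\ln Z$. Substituting into Eq. (23), we find

$$\Psi\ge\Psi_{\rm RS}-\frac{W-1}2V+(1-O(\sqrt\varepsilon))\frac C6 .$$

By the definition of $\kappa_r$ and homogeneity, $C\ge V^{3/2}/\sqrt{12\kappa_r}$. Minimizing over $V\ge0$ gives

$$\Psi\ge\Psi_{\rm RS}-8\kappa_r(W-1)^3(1+O(\sqrt\varepsilon))=\Psi_{\rm RS}-\kappa_r\varepsilon^3(1+O(\sqrt\varepsilon)).$$

All constants are independent of the depth, so the bound also holds for $r=\infty$. With Eq. (5), this completes the proof of Theorem 1. ∎

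## 7. Infinitely many steps of symmetry breaking

We prove Theorem 2 by induction on $r$. Theorem 1 gives $\alpha_1<\alpha_0$ for small $\varepsilon$. Suppose that $\alpha_r<\alpha_{r-1}$ for some $r\ge1$, and assume for a contradiction that $\alpha_{r+1}=\alpha_r$.

The idea is to shift the last reweighting parameter slightly. This produces a second trial that is almost optimal. We mix the two trials and show that half a step of survey propagation then goes below the supposed minimum.

### 7.1 Two almost optimal trials

We first show that $\alpha_r$ is attained. Replace the last step of each message by the deterministic field $-y_r^{-1}\ln\mathbb E_re^{-y_rh}$. The inequalities

$$\mathbb E\max(X,Y)\ge\max(\mathbb EX,\mathbb EY),\qquad \max(X,Y)\le X+Y\quad(X,Y\ge0),$$

applied to the vertex and edge terms respectively, give

$$P\ge\alpha_{r-1}-\frac{c\ln2}{2y_r}.$$

Thus $y_r$ stays bounded along a minimizing sequence. The functional extends continuously to $0\le y_1\le\dots\le y_r$, so compactness gives a minimizer. By Sec. 4.3 we may take it to be reduced.

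Its parameters are positive and distinct, and its last step is not almost surely deterministic. Otherwise a step could be merged or removed, contradicting $\alpha_r<\alpha_{r-1}$.

For small $\eta>0$, consider depth $r+1$ with parameters $(y_1,\dots,y_r,y_r+\eta)$. Embed the minimizer in two ways:

- In $\rho_0$, the field is sampled at step $r$, and step $r+1$ is deterministic.
- In $\rho_1$, step $r$ is deterministic, and the field is sampled at step $r+1$.

Put

$$\rho_s=(1-s)\rho_0+s\rho_1,\qquad\varphi(s)=\Psi(\rho_s)-c\alpha_r,\qquad v=G_{\rho_1-\rho_0}1,\qquad w=G_{\rho_1-\rho_0}^2\,1,$$

and abbreviate $D_s=D(\rho_s)$ and $Q_s=Q_{\rho_s}$. Below, estimates in $\eta$ refer to $\eta\to0$ with $c$ and the minimizer fixed. The constants in $O(\sqrt\varepsilon)$ remain absolute.

The value $\Psi(\rho_1)$ is that of the original minimizer with $y_r$ replaced by $y_r+\eta$. This is a smooth function of $y_r$ with an interior minimum. Using also Eq. (16) and the assumption $\alpha_{r+1}=\alpha_r$, we get

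$$\varphi(0)=0,\qquad\varphi(1)=O(\eta^2),\qquad D_0=0,\qquad\|D_1\|=O(\eta). \tag{24}$$

Let $\mathcal E$ be the event that some depth-$r$ node has two leaves with gap at most $1$. Outside $\mathcal E$, the two embeddings decorate all leaves of gap at most $1$ in the same way, so the bounded functions $v$ and $w$ vanish. By the growth property, the mean number of depth-$r$ nodes with gap at most $1$ is $e^{y_r}$, and each acquires a second child at rate $\eta$. Therefore

$$\mathbb P(\mathcal E)=O(\eta),\qquad\|v\|^2+\|w\|^2=O(\eta). \tag{25}$$

We also need a lower bound on $\|v\|$. Consider the event that exactly two leaves have gap at most $1$, that they are siblings, and that the second has gap $t$. Its probability density in $t\in(0,1)$ is at least $\eta e^{-2(y_r+\eta)}$. On this event, for $\tau>t$,

$$v=-c\,\mathbb E\big[\mathbb P_r(h>\tau)\,\mathbb P_r(h\le\tau-t)\big],$$

where $\mathbb P_r$ refers to the last step of the original chain. Since that step is not deterministic, $|v|$ is bounded below on an open set of pairs $(t,\tau)$ that does not depend on $\eta$. Hence

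$$\liminf_{\eta\to0}\ \|v\|^2/\eta>0. \tag{26}$$

### 7.2 The midpoint

Equations (13)–(15) give

$$\varphi'=-\langle D_s,v\rangle,\quad\varphi''''=\langle Jw,Q_sw\rangle,\quad D_s'=-v-JQ_sv,\quad D_s''=JQ_sw. \tag{27}$$

By Eqs. (24) and (25), the values and first derivatives of $\varphi$ at both endpoints are $o(\eta)$. Cubic Hermite interpolation gives $\varphi(\frac12)=\varphi''''(\xi)/384+o(\eta)$ for some $\xi\in(0,1)$. With Eq. (17),

$$\varphi(\tfrac12)\le\Big(\frac1{384}+O(\sqrt\varepsilon)\Big)\|w\|^2+o(\eta). \tag{28}$$

On the other hand,

$$D_{1/2}=\frac{D_0+D_1}2-\frac12\int_0^1\min(s,1-s)\,JQ_sw\,ds .$$

Since $J$ is an isometry and $Q_s=I+O(\sqrt\varepsilon)$,

$$\|D_{1/2}\|^2\ge\Big(\frac1{64}-O(\sqrt\varepsilon)\Big)\|w\|^2-o(\eta). \tag{29}$$

Now move from $\rho_{1/2}$ halfway to $\Phi\rho_{1/2}$. By Eqs. (15) and (17), the second derivative of $\Psi$ on this segment is at most $(2+O(\sqrt\varepsilon))\|D_{1/2}\|^2$. The move therefore lowers $\Psi$ by at least $(\frac14-O(\sqrt\varepsilon))\|D_{1/2}\|^2$.

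The new trial has depth $r+1$, so by assumption its value of $\Psi$ is at least $c\alpha_r$. Equations (28) and (29) then imply

$$0\le\Big(\frac1{384}-\frac1{256}+O(\sqrt\varepsilon)\Big)\|w\|^2+o(\eta).$$

The coefficient is negative when $\varepsilon$ is below an absolute constant. Thus $\|w\|^2=o(\eta)$.

Finally, integrate $D_s'$ from Eq. (27) and take the inner product with $v$. Using $\langle v,JQ_sv\rangle=\langle JQ_s1,w\rangle$ and Eq. (24), we obtain

$$\|v\|^2=-\int_0^1\langle JQ_s1,w\rangle\,ds+O(\eta^{3/2}).$$

The function $JQ_s1=R_{\Phi\rho_s}$ lies between $0$ and $c$, and $w$ is supported on $\mathcal E$. Hence

$$\|v\|^2\le c\sqrt{\mathbb P(\mathcal E)}\,\|w\|+O(\eta^{3/2})=o(\eta),$$

which contradicts Eq. (26).

Therefore $\alpha_{r+1}<\alpha_r$. The smallness required of $\varepsilon$ did not depend on $r$, so the induction holds on a single interval $(e,c_1)$. Since $\alpha\le\alpha_r$ for every $r$, Theorem 2 follows. ∎

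## 8. Discussions

The two theorems clarify the status of the mean field estimates in Ref. [1]. Just above $c=e$, the true correction to the RS formula is cubic, with the coefficient given by Eq. (7). The 1RSB hierarchy level has the correct exponent, which helps to explain its good numerical accuracy there. Nevertheless it is not exact, and no finite number of further steps makes it exact.

The Mézard–Parisi lower bound [15–17] is needed only for the upper bound on $x_0$ in Eq. (8). The matching lower bound on $x_0$ and Theorem 2 require only the older interpolation inequality [14].

Several questions remain open. We have not computed $\kappa$ or $c_1$ numerically, and the upper bound $125/36$ is probably far from sharp. We have not shown that the constants $\kappa_r$ increase strictly beyond $r=1$, so Theorem 2 does not determine the order of the 1RSB error. A formal expansion of the long range frustration equations [1, 6] gives a cubic law with constant $2/27$, and our bounds do not decide whether this value is correct. Finally, Sec. 7 depends on Eq. (17) and says nothing about large $c$, where the results for regular graphs [11, 13] suggest that one step suffices.
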